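\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title[Primes with a missing decimal digit]{Primes with a missing decimal digit:\\ a short proof and an asymptotic formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Fix a decimal digit $a_0$. We give a short proof of Maynard's theorem that $\asymp x^{\log 9/\log 10}/\log x$ primes below $x$ omit $a_0$, and we obtain the asymptotic formula which he predicted.

The new ingredient is a `Type II' estimate covering the whole range $[x^{1/3},x^{2/3}]$, which lets Vaughan's identity replace Harman's sieve. It comes from expanding only the leading digits in a Fourier series and removing the others by Cauchy--Schwarz. No computer calculation is needed.
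\end{abstract}
\maketitle

\section{Introduction}
Fix $a_0\in\{0,\dots,9\}$. Write $\cA$ for the set of positive integers whose decimal expansion omits $a_0$, and put $\cA(x)=\cA\cap[1,x)$. This is a thin set:
\[
\#\cA(x)\asymp x^{1-\delta},\qquad \delta=\frac{\log(10/9)}{\log 10}=0.04575\ldots.
\]
Erd\H{o}s, Mauduit and S\'ark\"ozy \cite{EMS} studied its distribution in residue classes, and Dartyge and Mauduit \cite{DM} found almost primes in it. Maynard \cite[Theorem 1.1]{May} determined the order of magnitude of the number of primes in $\cA(x)$, and Karwatowski \cite{Kar} carried this over to all bases greater than 10. In very large bases a much easier argument gives an asymptotic formula \cite{May2,Gra}. In base 10, as far as we know, the proof in \cite{May} has remained the only one, and the asymptotic formula predicted there has remained open.

We prove both statements by a short argument.

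\begin{thrm}\label{thrm:Main}
Let $\kappa=5/6$ if $(a_0,10)=1$, and let $\kappa=10/9$ otherwise. As $x\to\infty$ we have
\[
\#\{p\in\cA(x)\}=(\kappa+o(1))\frac{\#\cA(x)}{\log x}.
\]
In particular, for all $x\ge4$,
\[
\#\{p\in\cA(x)\}\asymp\frac{\#\cA(x)}{\log x}\asymp\frac{x^{\log 9/\log 10}}{\log x}.
\]
\end{thrm}

The second assertion is Maynard's theorem. His Type II estimate applies when one factor lies in $[x^{0.36},x^{0.425}]$. It depends on computed eigenvalues of $10^4\times10^4$ matrices and on separate studies of frequencies attached to lattices and to lines. Primes are then detected by Harman's sieve, with nine integrals evaluated numerically. Here these steps are replaced, respectively, by one application of Cauchy--Schwarz, one count of lattice points in a rectangle, and Vaughan's identity. Only the textbook results listed in Section \ref{sec:Basic} are quoted. We do not consider the companion result \cite[Theorem 1.2]{May} on many missing digits in large bases.

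Several of our tools are borrowed. The circle method set-up is Maynard's, as is the reduction of a bilinear sum to a count over pairs of frequencies. Lemmas \ref{lmm:Mass}, \ref{lmm:Sieve}, \ref{lmm:Hybrid} and \ref{lmm:Sup} are versions of Lemmas 10.6, 10.5, 10.7 and 10.1 of \cite{May}; we reprove them, following his ideas. Discarding a block of digits inside a Cauchy--Schwarz step is an idea of Mauduit and Rivat \cite{MR1,MR2}. Transfer operators for $L^1$ norms of digital Fourier transforms appear in Fouvry and Mauduit \cite{FM}; see also \cite{CVY}. We believe that Lemma \ref{lmm:Bilinear}, the partition of the minor arcs in Section \ref{sec:TypeII}, and the explicit weight in Lemma \ref{lmm:L1} are new.

\section{Outline}
Let $X=10^k$, and let $f_X$ be the indicator function of the permitted strings of $k$ digits, scaled to have mean 1. We want to evaluate $\sum_n\Lambda(n)f_X(n)$ with error $o(X)$. The Fourier coefficients of $f_X$ have $\ell^2$ norm $X^{\delta/2}$, and we show that their $\ell^1$ norm is $O(X^\alpha)$ with $\alpha=0.396$. So it is cheap to handle a digit in $\ell^2$ and expensive to handle it in $\ell^1$. We use the $\ell^1$ bound on as few digits as we can.

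Consider a bilinear sum $\sum u_mv_nf_X(mn)$, where $m$ has size $M\le X^{1/2}$. Write $X=UK$ with $U,K$ powers of 10. If $m$ and the class of $n$ modulo $U$ are fixed, then so are the last $\log_{10}U$ digits of $mn$. Cauchy--Schwarz removes these digits at the cost of a factor $U^\delta$ in the square of the sum, and we expand only the remaining $\log_{10}K$ digits. The diagonal terms are acceptable once $K$ is a little larger than $MX^\delta$. The other terms cost $K^{2\alpha}$ and typically save $\min(M,U)$. This wins throughout $X^{1/3}\le M\le X^{1/2}$.

The saving fails at frequencies $\theta$ for which $U\theta$ is close to a fraction with small denominator. For these we multiply $K$ by 10 and try again. The $\ell^1$ cost does not grow, because the frequencies which failed at the previous step carry little Fourier mass.

The frequencies which still fail when $U$ has dropped to $X^{1/4}$ are our major arcs. They do not depend on $M$, so we can apply Vinogradov's bound for the primes to them directly. This succeeds because $\alpha<2/5$.

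\section{Notation}
We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\mathbb{Z}$. A `power of 10' is one of $1,10,100,\dots$, and $X$ is always a large power of 10. We fix
\[
\alpha=0.396,\qquad R=X^{0.046},\qquad \epsilon=10^{-5},
\]
and note that $\delta<0.0458$. Sums written with a strict upper limit, such as $\sum_{a<K}$, start at 0. Sums such as $\sum_{m\le M}$ start at 1.

For $Y=10^j$, let $f_Y$ be the function of period $Y$ which, at $n=\sum_{i<j}n_i10^i$ with $n_i\in\{0,\dots,9\}$, equals $Y^\delta=(10/9)^j$ if no $n_i$ is $a_0$, and equals 0 otherwise. It has mean 1 and mean square $Y^\delta$. Put
\[
F_Y(\theta)=\frac1Y\Bigl|\sum_{n<Y}f_Y(n)e(n\theta)\Bigr|=\prod_{i<j}F_{10}(10^i\theta).
\]
For powers of 10 we then have
\begin{equation}\label{eq:Product}
F_Y\le1,\qquad F_{UV}(\theta)=F_U(\theta)F_V(U\theta).
\end{equation}
The Fourier coefficients $c_Y(a)$ of $f_Y$ satisfy
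\begin{equation}\label{eq:Fourier}
f_Y(n)=\sum_{a<Y}c_Y(a)e\Bigl(\frac{an}{Y}\Bigr),\qquad |c_Y(a)|=F_Y\Bigl(\frac aY\Bigr),\qquad\sum_{a<Y}|c_Y(a)|^2=Y^\delta.
\end{equation}
Finally, for $K$ a power of 10 and $Q,E\ge1$, we define the $K$-periodic set
\[
\cM_K(Q,E)=\{a\in\mathbb{Z}:\ qa\equiv h\ (\mathrm{mod}\ K)\text{ for some integers }1\le q\le Q,\ |h|\le E\}.
\]

\section{Structure of the paper}
Section \ref{sec:Decomp} deduces Theorem \ref{thrm:Main} from a major arc estimate, a Type I estimate and a Type II estimate (Propositions \ref{prpstn:Major}, \ref{prpstn:TypeI} and \ref{prpstn:TypeII}).

Section \ref{sec:TypeI} derives the Type I estimate from a Fourier bound, Lemma \ref{lmm:Mass}. Section \ref{sec:TypeII} derives the Type II estimate from the same lemma and a bilinear bound, Lemma \ref{lmm:Bilinear}.

Section \ref{sec:Fourier} proves all the Fourier bounds, including Lemma \ref{lmm:Mass}, and Section \ref{sec:Major} applies them to the major arcs. Section \ref{sec:Bilinear} proves Lemma \ref{lmm:Bilinear}.

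\section{Basic estimates}\label{sec:Basic}
Let $J\subseteq[1,X]$ be an interval of length $|J|$. The Siegel--Walfisz theorem \cite[Chapter 22]{Dav} says that if $(b,q)=1$ and $q\le(\log X)^C$, then
\begin{equation}\label{eq:SW}
\sum_{n\in J,\ n\equiv b\ (\mathrm{mod}\ q)}\Lambda(n)=\frac{|J|}{\phi(q)}+O_C\Bigl(\frac{X}{(\log X)^C}\Bigr).
\end{equation}
Vinogradov's estimates \cite[Chapter 25]{Dav} say that if $(b,q)=1$, $q\le2X$ and $|\theta-b/q|\le q^{-2}$, then
\begin{align}
\sum_{m\le X^{1/2}}\min\Bigl(\frac Xm,\frac1{\|m\theta\|}\Bigr)&\ll\Bigl(\frac Xq+X^{1/2}+q\Bigr)\log X,\label{eq:Vin1}\\
\sum_{n\in J}\Lambda(n)e(n\theta)&\ll\bigl(Xq^{-1/2}+X^{4/5}+X^{1/2}q^{1/2}\bigr)(\log X)^4.\label{eq:Vin2}
\end{align}
Vaughan's identity \cite[Chapter 24]{Dav} says that on the integers exceeding $Z$,
\begin{equation}\label{eq:Vaughan}
\Lambda=\mu_{\le Z}*\log-(\mu_{\le Z}*\Lambda_{\le Z})*1+\mu_{>Z}*(\Lambda_{>Z}*1),
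\end{equation}
where a subscript restricts the support.

We also use Dirichlet's approximation theorem, the divisor bound $\tau(n)=n^{o(1)}$, and Bernstein's inequality $\int_0^1|G'|\le2\pi Y\int_0^1|G|$ for trigonometric polynomials $G$ of degree at most $Y$ \cite[Chapter X, \S3]{Zyg}. Pick's theorem implies that a convex polygon of area $V>0$, with vertices in a plane lattice of determinant $K$, contains at most $6V/K$ lattice points.

For $M\ge1$, real $\theta_i$ and complex $z_i$ we have
\begin{equation}\label{eq:Fejer}
\sum_{m\le2M}\Bigl|\sum_iz_ie(m\theta_i)\Bigr|^2\ll M\sum_{\|\theta_i-\theta_j\|\le1/M}|z_iz_j|.
\end{equation}
To see this, insert the weight $\Phi(m/4M)$, where $\Phi(y)=(\sin\pi y)^2/(\pi y)^2$, extend the sum to all $m\in\mathbb{Z}$, and expand the square. Poisson summation gives $\sum_m\Phi(m/4M)e(m\theta)=4M\max(0,1-4M\|\theta\|)$.

\section{Decomposition and proof of Theorem \ref{thrm:Main}}\label{sec:Decomp}
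Let $I\subseteq[X/10,X)$ be an interval. All estimates will be uniform in $I$. We compare $\Lambda$ with a simple model, setting
\[
\Lambda_0(n)=\frac52\mathbf{1}_{(n,10)=1}=\frac52\sum_{m|(n,10)}\mu(m),\qquad w=\Lambda-\Lambda_0,\qquad S(\theta)=\sum_{n\in I}w(n)e(n\theta).
\]
Let $U_1$ be the largest power of 10 not exceeding $X^{1/4}$, and let $K_1=X/U_1$. The major arcs, and the minor arc part of $f_X$, are
\[
\cM=\cM_{K_1}(R,U_1),\qquad f^\flat(n)=\sum_{t<X,\ t\notin\cM}c_X(t)e\Bigl(\frac{tn}X\Bigr).
\]

\begin{prpstn}[Major arcs]\label{prpstn:Major}
For every $A>0$,
\[
\sum_{t<X,\ t\in\cM}F_X\Bigl(\frac tX\Bigr)\Bigl|S\Bigl(\frac tX\Bigr)\Bigr|\ll_A\frac X{(\log X)^A}.
\]
\end{prpstn}

\begin{prpstn}[Type I estimate]\label{prpstn:TypeI}
For any intervals $J_m\subseteq[1,X/m]$,
\[
\sum_{m\le X^{1/3}}\Bigl|\sum_{n\in J_m}f^\flat(mn)\Bigr|\ll X^{1-\epsilon}.
\]
\end{prpstn}

\begin{prpstn}[Type II estimate]\label{prpstn:TypeII}
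If $X^{1/3}/20\le M\le X^{1/2}$ and $|u_m|,|v_n|\le1$, then
\[
\sum_{m\le2M}\sum_{n\le X/M}u_mv_nf^\flat(mn)\ll X^{1-\epsilon}.
\]
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{thrm:Main} assuming Propositions \ref{prpstn:Major}, \ref{prpstn:TypeI} and \ref{prpstn:TypeII}]
We first show that
\begin{equation}\label{eq:Minor}
\sum_{n\in I}w(n)f^\flat(n)\ll X^{1-\epsilon}(\log X)^4.
\end{equation}
Apply \eqref{eq:Vaughan} with $Z=X^{1/3}$. Proposition \ref{prpstn:TypeI} handles $\Lambda_0$. It handles the first term of \eqref{eq:Vaughan} on writing $\log n=\int_1^ndy/y$. It also handles the part of the second term in which the argument of $\mu_{\le Z}*\Lambda_{\le Z}$ is at most $Z$.

That argument never exceeds $Z^2$. So what remains consists of two sums $\sum_{mn\in I}u_mv_nf^\flat(mn)$, with coefficients $O(\log X)$ supported on $m,n\ge Z/10$. Split each sum according to which variable is smaller, call that variable $m$, and restrict it to one of $O(\log X)$ ranges $(M,2M]$ with $Z/20\le M\le X^{1/2}$. Then $n$ runs over an interval $J_m\subseteq[1,X/M]$, and
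\[
\mathbf{1}_{J_m}(n)=\int_0^1e(n\xi)\sum_{j\in J_m}e(-j\xi)\,d\xi.
\]
The inner sum is independent of $n$ and is $O(\min(X,\|\xi\|^{-1}))$. The variables therefore separate at the cost of a factor $\log X$, and Proposition \ref{prpstn:TypeII} gives \eqref{eq:Minor}.

By \eqref{eq:Fourier}, \eqref{eq:Minor} and Proposition \ref{prpstn:Major}, we have $\sum_{n\in I}w(n)f_X(n)\ll_AX(\log X)^{-A}$. On $[X/10,X)$ we have $f_X=X^\delta\mathbf{1}_{\cA}$, including when $a_0=0$. Summing over the intervals $I=[X/10,X)\cap[1,x)$, and treating bounded $X$ trivially, we obtain
\[
\sum_{n\in\cA(x)}w(n)\ll_A\frac{x^{1-\delta}}{(\log x)^A}.
\]
For $j\ge1$, the block $\{10j,\dots,10j+9\}$ either misses $\cA$ or meets it in nine integers, over which $\Lambda_0$ sums to $9\kappa$. Hence $\sum_{n\in\cA(x)}\Lambda_0(n)=\kappa\#\cA(x)+O(1)$, and so
\[
\sum_{n\in\cA(x)}\Lambda(n)=\bigl(\kappa+O_A((\log x)^{-A})\bigr)\#\cA(x).
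\]
Proper prime powers contribute $O(x^{1/2}\log x)$. Only $o(\#\cA(x)/\log x)$ elements of $\cA$ lie below $x/(\log x)^2$, and the other primes have $\log p=(1+o(1))\log x$. This gives the asymptotic formula. The second assertion follows, since $\cA(x)$ contains 2 or 3 whenever $x\ge4$.
\end{proof}

\section{Type I estimate}\label{sec:TypeI}
We need the following bound, whose proof is in Section \ref{sec:Fourier}.

\begin{lmm}[Fourier mass near rationals]\label{lmm:Mass}
If $K$ is a power of 10 and $1\le Q\le E$, then
\[
\sum_{a<K}F_K\Bigl(\frac aK\Bigr)\ll K^\alpha,\qquad\sum_{a<K,\ a\in\cM_K(Q,E)}F_K\Bigl(\frac aK\Bigr)\ll(QE)^\alpha.
\]
\end{lmm}

The \emph{height} of an approximation $\theta=b/s+\beta$, with $s\ge1$ and $(b,s)=1$, is $H=s\max(1,X|\beta|)$. We restate Vinogradov's estimates in these terms.

\begin{lmm}[Exponential sums and height]\label{lmm:Height}
If $\theta$ has an approximation of height $H\le X^{1/2}$, then
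\[
\sum_{m\le X^{1/2}}\min\Bigl(\frac Xm,\frac1{\|m\theta\|}\Bigr)\ll\frac{X\log X}H,\qquad S(\theta)\ll\frac{X(\log X)^4}{H^{2/5}}.
\]
\end{lmm}

\begin{proof}
We find a reduced fraction $b'/q$ with $|\theta-b'/q|\le q^{-2}$ and $H/2\le q\le2X/H$. If $X|\beta|\le1$, take $b/s$. Otherwise $|s\theta-b|=H/X$, and Dirichlet's theorem gives a reduced fraction with $q\le2X/H$ and $|q\theta-b'|\le H/(2X)$. It differs from $b/s$, so
\[
1\le|bq-b's|\le\frac{qH}X+\frac{sH}{2X}\le\frac{qH}X+\frac12.
\]
Thus $q\ge X/(2H)\ge H/2$.

The first bound now follows from \eqref{eq:Vin1}, and it also controls the contribution of $\Lambda_0$ to $S(\theta)$. For $\Lambda$, use \eqref{eq:Vin2} and $X^{4/5}\le XH^{-2/5}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeI} assuming Lemma \ref{lmm:Mass}]
Summing geometric series, we bound the left hand side by
\[
\sum_{t<X,\ t\notin\cM}F_X\Bigl(\frac tX\Bigr)\sum_{m\le X^{1/3}}\min\Bigl(\frac Xm,\frac1{\|mt/X\|}\Bigr).
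\]
By Dirichlet's theorem, each $t/X$ has an approximation of some height $H\le X^{1/2}$, and then $t\in\cM_X(H,H)$. Since $K_1|X$ and $R\le U_1$, we have $\cM_X(R,R)\subseteq\cM$. So only heights $H>R$ occur. By Lemmas \ref{lmm:Mass} and \ref{lmm:Height}, the heights in $(2^jR,2^{j+1}R]$ contribute $O((2^jR)^{2\alpha-1}X\log X)$. The sum over $j\ge0$ is $O(XR^{-1/5})$, which is enough.
\end{proof}

\section{Type II estimate}\label{sec:TypeII}
For a power of ten $K\le X$ and a set $\cS\subseteq\{0,\dots,K-1\}$, put
\[
f_{K,\cS}(n)=\sum_{t<X,\ (t\bmod K)\in\cS}c_X(t)e\Bigl(\frac{tn}X\Bigr),\qquad\sigma_K(\cS)=\sum_{a\in\cS}F_K\Bigl(\frac aK\Bigr).
\]
The next lemma is the main step of the paper, and is proved in Section \ref{sec:Bilinear}.

\begin{lmm}[Bilinear bound]\label{lmm:Bilinear}
Let $X=UK$ with $U,K$ powers of 10. Let $1\le M\le K/R$ and $E=\min(M,U)$. Suppose that $\cS\subseteq\{0,\dots,K-1\}$ is disjoint from $\cM_K(R,E)$. Then for $|u_m|,|v_n|\le1$ we have
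\[
\Bigl|\sum_{m\le2M}\sum_{n\le X/M}u_mv_nf_{K,\cS}(mn)\Bigr|^2\ll X^{2+o(1)}\Bigl(\frac{X^\delta}R+\frac{U^\delta\sigma_K(\cS)^2}E\Bigr).
\]
\end{lmm}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeII} assuming Lemmas \ref{lmm:Mass} and \ref{lmm:Bilinear}]
Let $K_0$ be the least power of 10 with $K_0\ge MR$, so that $K_0\le10X^{0.546}\le K_1$. For powers of ten $K\in[K_0,K_1]$, put
\[
E_K=\min(M,X/K),\qquad\cN_K=\cM_K(R,E_K).
\]
We have $E_K\ge E_{K_1}=U_1\ge R$ and $K|K_1$. Thus $\cN_{K_1}=\cM$, and $\cM\subseteq\cN_K$ for every $K$. So $t\notin\cM$ exactly when $t\notin\cN_K$ for some $K$, and we sort such $t$ by the least such $K$. Explicitly, let
\[
\cS_K=\{0\le a<K:\ a\notin\cN_K,\ a\in\cN_{K'}\text{ for all powers of ten }K'\in[K_0,K)\}.
\]
Every condition here has period dividing $K$. Therefore $f^\flat=\sum_Kf_{K,\cS_K}$, a sum of $O(\log X)$ terms to which Lemma \ref{lmm:Bilinear} applies.

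Fix $K$, and write $U=X/K$, $E=E_K$ and $\sigma=\sigma_K(\cS_K)$. If $K=K_0$, then Lemma \ref{lmm:Mass} gives $\sigma\ll(RM)^\alpha$. If $K>K_0$, then $\cS_K\subseteq\cN_{K/10}$, and $F_K(a/K)\le F_{K/10}(10a/K)$ by \eqref{eq:Product}. Since $E_{K/10}\le10E$, the same lemma at scale $K/10$ gives $\sigma\ll(RE)^\alpha$. There are three cases.
\begin{enumerate}
\item If $E=M$, we use $M\gg X^{1/3}$ and $U\ll X^{2/3}$ to get
\[
U^\delta\sigma^2/E\ll U^\delta R^{2\alpha}M^{2\alpha-1}\ll X^{0.0306+0.0365-0.0693}.
\]
\item If $E=U$ and $K>K_0$, we use $U\gg X^{1/4}$ to get
\[
U^\delta\sigma^2/E\ll R^{2\alpha}U^{2\alpha+\delta-1}\ll X^{0.0365-0.0405}.
\]
\item If $E=U$ and $K=K_0$, we use $RM\le X^{0.546}$ and $U\gg X^{0.454}$ to get
\[
U^\delta\sigma^2/E\ll(RM)^{2\alpha}U^{\delta-1}\ll X^{0.4325-0.4332}.
\]
\end{enumerate}
All three bounds are $O(X^{-0.0002})$, and so is $X^\delta/R$. Each $K$ therefore contributes $O(X^{0.9999+o(1)})$, which proves the proposition.
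\end{proof}

\section{Fourier estimates}\label{sec:Fourier}
We begin with the bound which supplies the exponent $\alpha$.

\begin{lmm}[$L^1$ bound]\label{lmm:L1}
If $Y$ is a power of 10, then $\int_0^1F_Y(\theta)\,d\theta\ll Y^{\alpha-1}$.
\end{lmm}

\begin{proof}
Let $P(z)=1+z+\dots+z^9-z^{a_0}$, so that $F_{10}(\theta)=|P(e(\theta))|/9$. For $|\zeta|=1$, let $\mathbb{E}_\zeta$ denote the average over the ten solutions of $z^{10}=\zeta$. The monomials $1,z,\dots,z^9$ are orthonormal for this average, so $\mathbb{E}_\zeta|P|^2=9$.

When $z^{10}=\zeta$, the product $(1-z)P(z)$ equals $(1-\zeta)-z^{a_0}+z^{a_0+1}$ if $1\le a_0\le8$. It equals $z-\zeta$ if $a_0=0$, and $1-z^9$ if $a_0=9$. In every case $\mathbb{E}_\zeta|(1-z)P|^2\le2+|1-\zeta|^2$. Put
\[
\psi(z)=\bigl(12+|2-z|^2\bigr)^{1/2}.
\]
On the unit circle $|2-z|^2=1+2|1-z|^2$, and so
\[
\mathbb{E}_\zeta|(2-z)P|^2\le13+2|1-\zeta|^2=\psi(\zeta)^2.
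\]
The Poisson kernel expansion $3|2-z|^{-2}=\sum_{j\in\mathbb{Z}}2^{-|j|}z^j$ gives
\[
\mathbb{E}_\zeta\frac{\psi(z)^2}{|2-z|^2}=1+4\sum_{j\in\mathbb{Z}}2^{-10|j|}\zeta^j\le1+4\cdot\frac{1025}{1023}<5.01.
\]
By Cauchy--Schwarz, $\mathbb{E}_\zeta(|P|\psi)\le\sqrt{5.01}\,\psi(\zeta)$. Since $F_{10Y}(\theta)=F_{10}(\theta)F_Y(10\theta)$, it follows that
\begin{align*}
\int_0^1F_{10Y}(\theta)\psi(e(\theta))\,d\theta&=\frac19\int_0^1F_Y(y)\,\mathbb{E}_{e(y)}(|P|\psi)\,dy\\
&\le\frac{\sqrt{5.01}}9\int_0^1F_Y(y)\psi(e(y))\,dy.
\end{align*}
Now iterate, noting that $\psi\asymp1$ and $\sqrt{5.01}/9<0.2488<10^{\alpha-1}$.
\end{proof}

Call a family of points \emph{$Y$-spaced} if each interval of length $1/Y$ in $\mathbb{R}/\mathbb{Z}$ contains $O(1)$ of them, counted with multiplicity.

\begin{lmm}[Large sieve]\label{lmm:Sieve}
If $Y$ is a power of 10 and $(\theta_i)$ is $Y$-spaced, then
\[
\sum_iF_Y(\theta_i)\ll Y^\alpha,\qquad\sum_iF_Y(\theta_i)^2\ll Y^\delta.
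\]
\end{lmm}

\begin{proof}
We use Gallagher's argument \cite{Gal}. A trigonometric polynomial $G$ of degree at most $2Y$ satisfies $|G(\theta)|\le\int_\theta^{\theta+1/Y}(Y|G|+|G'|)$. By Bernstein's inequality, $\sum_i|G(\theta_i)|\ll Y\int_0^1|G|$. Both $F_Y$ and $F_Y^2$ have the form $|G|$. Their integrals are $O(Y^{\alpha-1})$ and $Y^{\delta-1}$, by Lemma \ref{lmm:L1} and Parseval's identity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmm:Mass}]
The first bound is a case of Lemma \ref{lmm:Sieve}. For the second, we may round $Q$ and $E$ up to powers of 10. By the first bound we may then assume that $QE\le K$.

Let $Q'\le Q$ be a power of 10, and consider those $a$ which satisfy the definition of $\cM_K(Q,E)$ with $Q'/10<q\le Q'$. Put $Y=Q'^2$ and $T=E/Q'$. Then $YT\le K$, so \eqref{eq:Product} gives
\[
F_K(a/K)\le F_Y(a/K)F_T(a/T).
\]
Each $a/K$ lies within $10T/K\le10/Y$ of a fraction $\xi\in\mathbb{R}/\mathbb{Z}$ with denominator at most $Q'$. For a given $\xi$, the integer $a$ is confined to $O(T)$ consecutive residues modulo $K$. The sum of $F_T(a/T)$ over these is $O(T^\alpha)$.

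Let $\theta_\xi$ maximize $F_Y$ on $[\xi-10/Y,\xi+10/Y]$. Distinct $\xi$ are at least $1/Y$ apart, so the $\theta_\xi$ are $Y$-spaced and $\sum_\xi F_Y(\theta_\xi)\ll Y^\alpha$. These $a$ therefore contribute $O((YT)^\alpha)=O((Q'E)^\alpha)$. Summing over $Q'$ completes the proof.
\end{proof}

On the major arcs we need to lose less from the part of the denominator coprime to 10.

\begin{lmm}[Hybrid bound]\label{lmm:Hybrid}
Let $W,Q,T$ be powers of 10 with $WQ^4T\le X$, and let $d|W$. Let $\mathcal{T}$ be the set of integers $0\le t<X$ such that $|t/X-b/(dq)|\le T/X$ for some integers $b$ and $1\le q\le Q$ with $(q,10)=1$. Then
\[
\sum_{t\in\mathcal{T}}F_X\Bigl(\frac tX\Bigr)\ll(dT)^\alpha Q^{2\delta}.
\]
\end{lmm}

\begin{proof}
Put $V=Q^2$. Let $\mathcal{F}\subseteq\mathbb{R}/\mathbb{Z}$ be the set of fractions whose denominator is at most $Q$ and coprime to 10. Its elements are at least $1/V$ apart, and multiplication by 10 permutes them.

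Since $d|X$ and $(d,q)=1$, each $t\in\mathcal{T}$ satisfies $t/X\equiv j/d+\theta\pmod1$, where $0\le j<d$ and $\theta\in X^{-1}\mathbb{Z}$ lies within $T/X$ of some $\xi\in\mathcal{F}$. Let $D$ be the largest power of 10 not exceeding $d$. As $d|W$ and $WV^2\le X/T$, \eqref{eq:Product} gives
\[
F_X(t/X)\le F_D(j/d+\theta)\,F_V(W\theta)F_V(WV\theta)\,F_T(X\theta/T).
\]
By Lemma \ref{lmm:Sieve}, the sum of the first factor over $j$ is $O(d^\alpha)$, uniformly in $\theta$. For each $\xi$, the sum of the last factor over $\theta$ is $O(T^\alpha)$.

Among the $\theta$ belonging to $\xi$, let $\theta_\xi$ maximize the product of the two middle factors. Since $WVT/X\le1/V$, both families $(W\theta_\xi)$ and $(WV\theta_\xi)$ are $V$-spaced. Cauchy--Schwarz and Lemma \ref{lmm:Sieve} now give
\[
\sum_\xi F_V(W\theta_\xi)F_V(WV\theta_\xi)\ll V^\delta.\qedhere
\]
\end{proof}

\begin{lmm}[Pointwise bound]\label{lmm:Sup}
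Let $\theta=b/s+\beta$, where $(b,s)=1$, $s$ has a prime factor other than 2 and 5, and $|\beta|\le1/(2sX^{1/2})$. Then $F_X(\theta)\ll\exp(-c\log X/\log s)$, where $c>0$ is absolute.
\end{lmm}

\begin{proof}
For $1\le10^i\le X^{1/2}$ we have $\|10^i\theta\|\ge1/(2s)$. Also $\|10y\|=10\|y\|$ whenever $\|y\|\le1/20$. So every run of $\lfloor\log_{10}s\rfloor+1$ consecutive such $i$ contains one with $\|10^i\theta\|>1/20$. Two of the permitted digits are consecutive, so for this $i$
\[
F_{10}(10^i\theta)\le\frac{7+2\cos(\pi/20)}9<1.
\]
The product formula for $F_X$ finishes the proof.
\end{proof}

\section{Major arcs}\label{sec:Major}
\begin{proof}[Proof of Proposition \ref{prpstn:Major}]
For each $t\in\cM$ with $0\le t<X$, choose a relation $rt=b'K_1+h$ with $1\le r\le R$ and $|h|\le U_1$. Dividing by $rX$ gives
\[
\frac tX=\frac bs+\beta,\qquad(b,s)=1,\qquad s|rU_1,\qquad X|\beta|\le\frac{U_1}r.
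\]
This approximation has height $H\le U_1^2\le X^{1/2}$.

Write $s=dq$, where $d$ is composed of the primes 2 and 5 and $(q,10)=1$. Then $q\le R$. If $2^i$ or $5^i$ divides $r$, then $10^i\le R^4$. Hence $d$ divides $W$, the largest power of 10 not exceeding $U_1R^4$. Let $Q$ and $T$ be the least powers of 10 with $Q\ge q$ and $T\ge X|\beta|$. Then
\[
dQT\asymp H,\qquad WQ^4T\le10^5U_1^2R^8\le X.
\]
By Lemmas \ref{lmm:Hybrid} and \ref{lmm:Height}, and since $2\delta<\alpha$, the $t$ with a given triple $(d,Q,T)$ contribute
\[
\ll(dQT)^{\alpha-2/5}X(\log X)^4=(dQT)^{-1/250}X(\log X)^4.
\]
There are $O((\log X)^4)$ triples. With $B=250(A+8)$, the $t$ with $H>(\log X)^B$ therefore contribute $O_A(X(\log X)^{-A})$.

Only $O((\log X)^{3B})$ values of $t$ have $H\le(\log X)^B$. It suffices to show that each contributes $O_C(X(\log X)^{-C})$ for every $C$. If $q>1$, this follows from Lemma \ref{lmm:Sup} and the bound $S(t/X)\ll X$.

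If $q=1$, then $\phi(10d)=4d$, and an integer is coprime to $10d$ exactly when it is coprime to 10. So by \eqref{eq:SW}, the sum of $w=\Lambda-\Lambda_0$ over any residue class modulo $10d$, in any subinterval of $I$, is $O_C(X(\log X)^{-B-C})$. Split $S(t/X)$ into these classes and remove $e(n\beta)$ by partial summation. This loses a factor $O(d(1+X|\beta|))=O(H)$, and gives the required bound.
\end{proof}

\section{Bilinear sums}\label{sec:Bilinear}
Only Lemma \ref{lmm:Bilinear} remains. We keep its notation and hypotheses, and put
\[
N=\frac XM,\qquad L=\frac NU=\frac KM\ge R.
\]
For $a,b\in\cS$, let $\nu(a,b)$ be the number of pairs $1\le n,n'\le N$ with
\begin{equation}\label{eq:Pairs}
n'\equiv n\pmod U,\qquad\Bigl\|\frac{an'-bn}X\Bigr\|\le\frac1M.
\end{equation}

\begin{lmm}[Counting pairs]\label{lmm:Count}
For $a,b\in\cS$ we have
\[
\nu(a,b)\ll NL\Bigl(\frac1{(1+|a-b|)R}+\frac1E\Bigr).
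\]
\end{lmm}

\begin{proof}
Put $\Delta=1+|a-b|\le K$ and $n'=n+rU$. Since $X=UK$, the second condition in \eqref{eq:Pairs} says that
\begin{equation}\label{eq:Linear}
|(a-b)n+Uh|\le N\quad\text{for some }h\equiv ar\pmod K.
\end{equation}
So $(r,h)$ belongs to the lattice $\Gamma=\{(r,h)\in\mathbb{Z}^2:h\equiv ar\ (\mathrm{mod}\ K)\}$, which has determinant $K$. It also lies in the rectangle $|r|\le L$, $|h|\le\Delta L$. Let $\mathcal{P}$ be the set of points of $\Gamma$ in this rectangle. For each of them, \eqref{eq:Linear} has $O(1+N/\Delta)$ solutions $n\le N$. Thus
\begin{equation}\label{eq:Nu}
\nu(a,b)\ll\#\mathcal{P}+\frac N\Delta\#\mathcal{P}.
\end{equation}
For each $r$ there are $O(1+\Delta L/K)=O(L)$ values of $h$. The first term of \eqref{eq:Nu} is therefore $O(L^2)$, and $L^2=NL/U\le NL/E$.

For the second term it suffices to show that
\begin{equation}\label{eq:Points}
\#\mathcal{P}\ll\frac LR+\frac{\Delta L}E.
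\end{equation}
If $\mathcal{P}$ spans $\mathbb{R}^2$, Pick's theorem applied to its convex hull gives $\#\mathcal{P}\ll\Delta L^2/K=\Delta L/M\le\Delta L/E$. Otherwise $\mathcal{P}$ consists of integer multiples of one non-zero vector $(r_0,h_0)\in\Gamma$. Since $a\notin\cM_K(R,E)$ and $E<K$, we have $|r_0|>R$ or $|h_0|>E$. Hence $\#\mathcal{P}\le1+2L/R+2\Delta L/E$, which gives \eqref{eq:Points} because $L\ge R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmm:Bilinear}]
We first separate the leading digits from the others. Let $\ell=\ell(n)\in[0,U)$ be the residue of $n$ modulo $U$. Then
\[
f_X(n)=f_U(n)f_K\Bigl(\frac{n-\ell}U\Bigr)=\sum_{a<K}c_K(a)f_U(n)e\Bigl(-\frac{a\ell}X\Bigr)e\Bigl(\frac{an}X\Bigr).
\]
The term indexed by $a$ is $e(an/X)$ times a function of period $U$. So it involves only the frequencies $t/X$ with $t\equiv a\pmod K$. It follows that $f_{K,\cS}(n)$ is the same sum restricted to $a\in\cS$. Now
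\[
e\Bigl(-\frac{a\ell}X\Bigr)=\sum_{j\ge0}\frac{(-2\pi i)^j}{j!}\Bigl(\frac aK\Bigr)^j\Bigl(\frac\ell U\Bigr)^j,
\]
and $\sum_j(2\pi)^j/j!$ converges. It is therefore enough to prove the stated bound for
\[
\Sigma=\sum_{m\le2M}\sum_{n\le N}u_mv_ng(mn)\sum_{a\in\cS}\gamma_ae\Bigl(\frac{amn}X\Bigr),
\]
uniformly over $g$ of period $U$ with $|g|\le f_U$, and over coefficients with $|\gamma_a|\le F_K(a/K)$.

The value $g(mn)$ depends only on $m$ and the class of $n$ modulo $U$. By Cauchy--Schwarz in these two variables, $|\Sigma|^2\le\Sigma_1\Sigma_2$, where
\[
\Sigma_1=\sum_{m\le2M}\sum_{s\le U}f_U(ms)^2,\qquad
\Sigma_2=\sum_{s\le U}\sum_{m\le2M}\Bigl|\sum_{\substack{n\le N\\ n\equiv s\ (\mathrm{mod}\ U)}}\sum_{a\in\cS}v_n\gamma_ae\Bigl(\frac{amn}X\Bigr)\Bigr|^2.
\]
Since $f_U$ has mean square $U^\delta$, the divisor bound gives
\[
\Sigma_1\le X^{o(1)}\sum_{n\le2MU}f_U(n)^2\ll X^{o(1)}MU^{1+\delta}.
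\]
Applying \eqref{eq:Fejer} for each $s$, and then Lemma \ref{lmm:Count}, we find that
\[
\Sigma_2\ll M\sum_{a,b\in\cS}|\gamma_a\gamma_b|\,\nu(a,b)\ll XL\Bigl(\frac1R\sum_{a,b\in\cS}\frac{|\gamma_a\gamma_b|}{1+|a-b|}+\frac{\sigma_K(\cS)^2}E\Bigr).
\]
The last double sum is $O(K^\delta\log X)$, by \eqref{eq:Fourier} and the inequality $2|\gamma_a\gamma_b|\le|\gamma_a|^2+|\gamma_b|^2$. Finally $MUL=X$ and $UK=X$, so
\[
|\Sigma|^2\ll X^{2+o(1)}\Bigl(\frac{X^\delta}R+\frac{U^\delta\sigma_K(\cS)^2}E\Bigr).
\]
This proves Lemma \ref{lmm:Bilinear}, and with it Theorem \ref{thrm:Main}.
\end{proof}

\end{document}
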